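\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Coker}{Coker}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\tX}{\widetilde X}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Smoothings in low multiplicity]{On smoothings of normal surface singularities of low multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
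\maketitle

\section*{Introduction}

Our aim is to decide, for every multiplicity except one, whether all normal surface singularities of that multiplicity are smoothable. A singularity is smoothable if it is the special fibre of a flat family whose general fibre is smooth. Some normal surface singularities are not, and one would like to know where this begins.

Let us recall what is known. In multiplicity at most three the embedding dimension is at most four, so the singularity is determinantal, and it is smoothable by a theorem of Schaps (\cite{Sch}). Gorenstein singularities of multiplicity at most five have codimension at most three and are also smoothable (\cite{Wal}). So are all rational singularities (\cite{Ar}). From multiplicity four on the versal base space may be reducible, and to our knowledge there has been no result covering all singularities of a given multiplicity. Non-smoothable examples go back to Mumford and Pinkham (\cite{Mu}, \cite{Pi}), who found them among cones over curves. In particular, a simple elliptic singularity of multiplicity at least ten is not smoothable. Further obstructions, of a topological nature, were given by Wahl and by Looijenga and Wahl (\cite{Wa1}, \cite{LW}); see \cite{Gr2} for a survey. Ten is the lowest multiplicity of a non-smoothable example that we have found in the literature. This leaves the multiplicities from four to nine.

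We prove that \emph{every normal surface singularity $X$ of multiplicity at most five is smoothable} (Theorem~\ref{five}). The proof also gives the dimension of the versal base space in these multiplicities:
\[
\dim\Def(X)=h^1(\Theta_{\tX})+12p_g-2h^1(\omega_{\tX}^{-1})+2\ell(X)\,.
\]
Here $\tX$ is the minimal good resolution and $\ell(X)$ is the colength of the square of the canonical module in its reflexive hull (Definition~\ref{ell}). In the other direction we prove that \emph{there are non-smoothable normal surface singularities of every multiplicity $k\ge7$}, and Gorenstein ones of every multiplicity $k\ge8$ (Theorem~\ref{seven} and Theorem~\ref{eight}). The least multiplicity of a non-smoothable normal surface singularity is therefore six or seven. We have not been able to decide which; see Section~\ref{six}.

In both directions we regard $X$ as a finite cover of the plane. For Theorem~\ref{five} we apply the structure theorems of Casnati and Ekedahl (\cite{CE}, \cite{Ca}) on the punctured plane, where they are available even if $X$ is not Gorenstein. We then extend across the origin by means of the algebras which occur in Bhargava's parametrization of quartic and quintic rings (\cite{Bh1}, \cite{Bh2}, \cite{Wo}). The examples come from a dimension count, of the kind used by Iarrobino for fat points and by Greuel for curves (\cite{Ia}, \cite{Gr1}). For surfaces the difficulty is that Wahl's formula for the dimension of a smoothing component contains a term which depends on the smoothing. We bound this term by $\ell(X)$, and we construct a family too large for the bound by moving the branch curve on the blow up of the plane.

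\section{Preliminaries}

\subsection{Results on smoothings}
We work with complex analytic germs. Let $X$ be a normal surface singularity, which we always assume to be singular. We write $\tX$ for its minimal good resolution, $p_g=h^1(\cO_{\tX})$ for its geometric genus and $\Def(X)$ for the base of its semi-universal deformation. A \emph{smoothing component} is an irreducible component of $\Def(X)$ with smooth general fibre. By openness of versality (\cite{Bi}), a point of a small representative of $\Def(X)$ lies on a smoothing component if and only if all singular points of the fibre over it are smoothable.

Let $Y$ be either $X$ or the total space $\cX$ of a smoothing $t:\cX\to(\CC,0)$. Then $Y$ is Cohen--Macaulay with an isolated singularity. For $j\in\mathbb Z$ we let $\omega_Y^{[j]}$ be the module of sections of $\omega_Y^{\otimes j}$ on the punctured spectrum of $\cO_Y$. Put
\[
\alpha_j(\cX)=\dim_\CC\Coker\bigl(\omega_{\cX}^{[j]}\to\omega_X^{[j]}\bigr)\,.
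\]

The following formula is from \cite[Theorem 3.13]{Wa1}. The two assumptions on which it depended there were proved in \cite{GL} and \cite{Lo}; see also \cite{Wa2}.

\begin{theorem}[Wahl, Greuel--Looijenga, Looijenga]\label{wahl}
The component of $\Def(X)$ on which a smoothing $\cX$ occurs has dimension
\[
h^1(\Theta_{\tX})+12p_g-2h^1(\omega_{\tX}^{-1})+2\alpha_{-1}(\cX)\,.
\]
\end{theorem}

\subsection{Results on covers and curves}
By a \emph{cover} we mean a finite flat morphism. It is \emph{Gorenstein} if its fibres are. The next theorem is proved in \cite{CE} and \cite{Ca}, and over an arbitrary base in \cite[Section 3]{LVW}.

\begin{theorem}[Casnati--Ekedahl, Casnati]\label{ce}
Let $Y\to U$ be a Gorenstein cover of degree $k\in\{3,4,5\}$ of an integral noetherian scheme over $\CC$. There is a vector bundle $E$ of rank $k-1$ on $U$ such that $Y$ is isomorphic over $U$ to the subscheme of $\PP(E)$ defined by
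\begin{enumerate}
\item[(i)] a section of $\Sym^3E\otimes\det E^{-1}$, if $k=3$;
\item[(ii)] a section of $\Sym^2E\otimes F^\vee$, with $F$ a vector bundle of rank $2$, if $k=4$;
\item[(iii)] the $4\times4$ Pfaffians of a section of $\bigwedge^2F\otimes E\otimes\det E^{-1}$, with $F$ a vector bundle of rank $5$, if $k=5$.
\end{enumerate}
\end{theorem}

Our examples start from a general curve. Besides the Brill--Noether and Gieseker--Petri theorems (see \cite{ACGH}) we need the maximal rank theorem for quadrics (\cite{JP}).

\begin{theorem}[Jensen--Payne]\label{jp}
Let $r\ge3$ and $g\ge(r+1)(g-d+r)$. If $H\subseteq H^0(C,A)$ is a general linear series of rank $r$ and degree $d$ on a general curve $C$ of genus $g$, then $\Sym^2H\to H^0(C,2A)$ is injective or surjective.
\end{theorem}

\subsection{The square of the canonical module}

\begin{definition}\label{ell}
For a normal surface singularity $X$ we set
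\begin{align*}
\ell(X)&=\dim_\CC\Coker\bigl(\Sym^2\omega_X\to\omega_X^{[2]}\bigr)\,,\\
\beta(X)&=h^1(\Theta_{\tX})+12p_g-2h^1(\omega_{\tX}^{-1})+2\ell(X)\,.
\end{align*}
\end{definition}

The numbers $\alpha_j$ have recently been studied by Park and Shin (\cite{PS}) in connection with the smallest smoothing components. We are interested in the largest ones. The following lemma is an instance of local duality, for which we claim no novelty.

\begin{lemma}\label{dual}
For every smoothing, $\alpha_{-1}(\cX)=\alpha_2(\cX)$.
\end{lemma}
\begin{proof}
Let $\mathcal U$ be the punctured spectrum of $\cO_\cX$. Then $\alpha_j(\cX)$ is the dimension of the kernel of $t$ on $H^1(\mathcal U,\omega^{\otimes j})$. Put $M=\omega_\cX^{[2]}$. By local duality, $H^1(\mathcal U,\omega^{\otimes 2})=H^2_{\mathfrak m}(M)$ is dual to $\Ext^1(M,\omega_\cX)$, which has finite length because $M$ is invertible on $\mathcal U$. Since $\omega_\cX$ has depth three, restriction to $\mathcal U$ is an isomorphism
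\[
\Ext^1(M,\omega_\cX)\simeq\Ext^1_{\mathcal U}(\omega^{\otimes2},\omega)=H^1(\mathcal U,\omega^{-1})\,.
\]
Finally, the kernel of $t$ has the same dimension on a module of finite length as on its dual.
\end{proof}

\begin{proposition}\label{upper}
Every smoothing component of $X$ has dimension at most $\beta(X)$. Equality holds for the component of $\cX$ if $\Sym^2\omega_\cX\to\omega_\cX^{[2]}$ is surjective.
\end{proposition}
\begin{proof}
The map $\omega_\cX\to\omega_X$ is surjective, as $\cX$ is Cohen--Macaulay. So the image of $\omega_\cX^{[2]}$ in $\omega_X^{[2]}$ contains the image of $\Sym^2\omega_X$, and equals it if $\Sym^2\omega_\cX\to\omega_\cX^{[2]}$ is surjective. Hence $\alpha_2(\cX)\le\ell(X)$, with equality in that case. Now apply Lemma~\ref{dual} and Theorem~\ref{wahl}.
\end{proof}

\section{Multiplicity at most five}

\subsection{The universal algebras}
Fix $k\in\{3,4,5\}$. Let $V$ be the vector space of binary cubic forms if $k=3$, of pairs of ternary quadratic forms if $k=4$, and of skew $5\times5$ matrices of linear forms in four variables if $k=5$. An element $v\in V$ defines a subscheme $Z_v\subseteq\PP^{k-2}$, by its $4\times4$ Pfaffians in the last case. Let $Z\subset\PP^{k-2}\times V$ be the total space, with projection $q:Z\to V$. Let $V^\circ$ be the open set where $Z_v$ is finite.

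\begin{lemma}\label{codim}
Both $V\setminus V^\circ$ and the image of the singular locus of $Z$ have codimension at least three in $V$.
\end{lemma}
\begin{proof}
For $k=3,4$ the scheme $Z$ is a vector bundle over $\PP^{k-2}$, so it is smooth. If $k=3$, then $V\setminus V^\circ=\{0\}$. If $k=4$, it consists of the pairs with a common factor, and has dimension $8$ in a space of dimension $12$.

Let $k=5$ and view $v$ as a linear map $\CC^4\to\bigwedge^2\CC^5$. The Pfaffians define the cone over the Grassmannian $G=G(2,5)\subset\PP^9$, which is smooth away from its vertex. Thus $Z$ is singular at $(x,v)$ only if $v(x)=0$. The non-injective $v$ have codimension $7$, so we may disregard them.

The injective $v$ form a bundle over the $24$-dimensional variety of $3$-planes $\Lambda\subset\PP^9$, and $Z_v\simeq\Lambda\cap G$. Suppose $\Lambda\cap G$ contains an irreducible curve, spanning an $r$-plane. This $r$-plane is spanned by an $(r+1)$-dimensional family of $(r+1)$-tuples of points of $G$. As $\dim G=6$, such $r$-planes depend on at most $5(r+1)$ parameters. If $r=1$ they depend on at most $9$, since the line through two general points of $G$ is not contained in $G$. The $3$-planes through a given $r$-plane depend on $6(3-r)$ parameters. In each of the cases $r=1,2,3$ we get at most $21$ parameters for $\Lambda$.
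\end{proof}

For $k=4,5$ the algebra in the next lemma is the one of \cite{Bh1} and \cite{Bh2}, and the construction follows Wood (\cite{Wo}).

\begin{lemma}\label{algebra}
The map $q$ is a Gorenstein cover of degree $k$ over $V^\circ$. Moreover:
\begin{enumerate}
\item[(i)] there is a commutative $\cO_V$-algebra $\mathcal A$, free of rank $k$, whose restriction to $V^\circ$ is $q_*\cO_Z$;
\item[(ii)] over $V^\circ$ we have $\omega_{Z/V}\simeq\cO_Z(1)$ and an exact sequence of vector bundles
\[
0\to\cO^{\,k(k-3)/2}\to H^0(\PP^{k-2},\cO(2))\otimes\cO\to q_*\cO_Z(2)\to0\,.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Over $V^\circ$ the sheaf $\cO_Z$, as well as each $\cO_{Z_v}$, is resolved by the Koszul complex or by the Pfaffian complex of \cite{BE}. For $k=3,4,5$ these are
\begin{gather*}
\cO(-3)\to\cO\,,\qquad \cO(-4)\to\cO(-2)^2\to\cO\,,\\
\cO(-5)\to\cO(-3)^5\to\cO(-2)^5\to\cO\,.
\end{gather*}
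So $q$ is flat there. The complexes are self-dual, which gives $\omega_{Z/V}\simeq\cO_Z(1)$. Twisting by $\cO(2)$ and taking direct images gives the sequence in (ii).

Without the twist only the first and last terms have cohomology, and we get an exact sequence $0\to\cO\to q_*\cO_Z\to\cO^{k-1}\to0$. It is split by the trace, so $q_*\cO_Z$ is free on $V^\circ$. Its structure constants extend to $V$ by Lemma~\ref{codim}, and the extensions define $\mathcal A$.
\end{proof}

\subsection{The smoothing}
Let $X$ be a normal surface singularity of multiplicity $k\in\{3,4,5\}$. Two general elements $x,y$ of the maximal ideal make $\cO_X$ a free algebra of rank $k$ over $R=\CC\{x,y\}$.

\begin{proposition}\label{pullback}
There is a holomorphic map germ $\eta:(\CC^2,0)\to V$, taking the complement of the origin to $V^\circ$, such that $\cO_X\simeq\eta^*\mathcal A$.
\end{proposition}
\begin{proof}
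Let $U$ be the punctured spectrum of $R$. Since $X$ is normal, $\Spec\cO_X$ is regular over $U$, so it is a Gorenstein cover there and Theorem~\ref{ce} applies. Every vector bundle on $U$ is trivial, because its module of sections is reflexive and hence free. After trivializing $E$ and $F$, the section in Theorem~\ref{ce} becomes an element $\eta$ of $V\otimes\Gamma(U,\cO)=V\otimes R$. It maps $U$ to $V^\circ$, and the algebras $\cO_X$ and $\eta^*\mathcal A$ are isomorphic over $U$. Both are free over $R$, so both are recovered by taking sections over $U$.
\end{proof}

\begin{proposition}\label{smoothing}
For general $v\in V$, the pull-back of $\mathcal A$ by $\eta+tv$ defines a smoothing $\cX$ of $X$, and $\Sym^2\omega_\cX\to\omega_\cX^{[2]}$ is surjective.
\end{proposition}
\begin{proof}
Let $B$ be a small ball in $\CC^2$. Pull back $\Spec\mathcal A$ by the submersion $B\times V\to V$, $(p,v)\mapsto\eta(p)+v$. We get a cover of $B\times V$, and thus a flat family of surfaces $X_v$ over $V$ with $X_0=X$. Let $\Sigma\subset B\times V$ be the analytic set of pairs $(p,v)$ such that $\eta(p)+v\notin V^\circ$ or $X_v$ is singular at some point over $p$.

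The preimage in $B\times V$ of the two sets in Lemma~\ref{codim} has dimension less than $\dim V$. Over its complement the total space of the family is smooth. By Sard's theorem the image of $\Sigma$ in $V$ therefore has measure zero. Since $\Sigma$ meets $B\times\{0\}$ only at the origin, its germ is finite over $(V,0)$, and the image of this germ is a proper analytic germ. A general line $\CC v$ meets it only in $0$. The family $\cX$ over such a line is a smoothing, and $\eta+tv$ maps the punctured spectrum of $S=\CC\{x,y,t\}$ to $V^\circ$.

Consider the sequence in Lemma~\ref{algebra} (ii) on this punctured spectrum. Its first map extends to an injective map of free $S$-modules. The cokernel has projective dimension at most one, so it has depth at least two and equals its module of sections on the punctured spectrum. That module is $\omega_\cX^{[2]}$. Hence $\omega_\cX^{[2]}$ is generated by the quadratic forms, which are sums of products of sections of $\cO(1)\simeq\omega_\cX$.
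\end{proof}

We can now state the first main result.

\begin{theorem}\label{five}
Every normal surface singularity $X$ of multiplicity at most five is smoothable. All irreducible components of $\Def(X)$ are smoothing components, and
\[
\dim\Def(X)=h^1(\Theta_{\tX})+12p_g-2h^1(\omega_{\tX}^{-1})+2\ell(X)\,.
\]
\end{theorem}
\begin{proof}
There is a smoothing for which $\Sym^2\omega_\cX\to\omega_\cX^{[2]}$ is surjective. This is clear in multiplicity two, where $X$ is a hypersurface, and otherwise it is Proposition~\ref{smoothing}. The singular points of nearby fibres in the semi-universal deformation are again normal of multiplicity at most five, so they are smoothable too. Thus every point of $\Def(X)$ lies on a smoothing component. The formula follows from Proposition~\ref{upper}.
\end{proof}

\begin{remark}
For the cone over the rational normal curve of degree $k$ one has $h^1(\Theta_{\tX})=k-1$ and $h^1(\omega_{\tX}^{-1})=\ell(X)=k-3$. The formula gives $k-1$, the dimension of the Artin component.
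\end{remark}

\section{Non-smoothable singularities}

\subsection{Cones and blowing up}
Let $f:C\to\PP^1$ be a simply branched cover of degree $k\ge2$ by a smooth connected curve of genus $g$. Put $L=f^*\cO(1)$ and $\omega_f=K_C+2L$, and write
\[
f_*\cO_C=\cO\oplus\bigoplus_{i=1}^{k-1}\cO(-d_i)\,,\qquad
f_*\omega_f^{\otimes2}=\bigoplus_{i=1}^{k}\cO(n_i)\,.
\]
The $d_i$ are positive. We assume that the $n_i$ are positive as well, as they will be in our examples.

Let $X$ be the germ at the vertex of $\Spec\bigoplus_{j\ge0}H^0(C,jL)$. It is a normal surface singularity and a cover of degree $k$ of $(\CC^2,0)$. Let $\sigma:W\to B$ be the blow up of a small ball, with exceptional curve $P$. Then $W$ is a disc bundle over $P=\PP^1$, and we write $\cO(1)=\cO_W(-P)$. The resolution $\tX=W\times_{\PP^1}C$ is a disc bundle $p:\tX\to C$ in $L^{-1}$, and we identify $C$ with its zero section. Let $\rho:\tX\to W$ be the projection. The trace zero part of $\rho_*\cO_{\tX}$ is the bundle $\cE_0=\bigoplus\cO(-d_i)$ on $W$. Put $u=h^1(W,\mathcal End\,\cE_0)$.

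\begin{lemma}\label{invariants}
We have $h^1(\cO_{\tX}(-C))=p_g-g$ and
\begin{align*}
g&=\sum_i(d_i-1)\,, & p_g&=\sum_i\binom{d_i}2\,,\\
h^1(\omega_{\tX}^{-1})&=\sum_i\binom{n_i-1}2\,, & u&=\sum_{d_i>d_j}\binom{d_i-d_j}2\,.
\end{align*}
\end{lemma}
\begin{proof}
For a vector bundle $F$ on $C$ we have $H^1(\tX,p^*F)=\bigoplus_{j\ge0}H^1(C,F\otimes L^j)$, and similarly on $W$. On $\PP^1$ we have $\sum_{j\ge0}h^1(\cO(j-d))=\binom d2$ for $d\ge0$. This gives everything except $h^1(\omega_{\tX}^{-1})$. For that, note that $\omega_{\tX}=p^*(K_C+L)$ and that $H^1(-K_C+(j-1)L)$ is dual to $H^0(2\omega_f-(j+3)L)$. The latter has dimension $\sum_i\max(0,n_i-j-2)$. Now sum over $j\ge0$.
\end{proof}

\subsection{Moving the branch curve}
Choose coordinates so that the branch points $w_1,\dots,w_b$ of $f$ lie in the chart $w=y/x$. The branch curve of $\rho$ consists of the disjoint discs $w=w_i$. Fix a large integer $N$, let $T$ be the germ at $0$ of the affine space with coordinates $t_{ij}$, $1\le i\le b$, $0\le j\le N$, and move the discs to
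\[
w=w_i+\sum_jt_{ij}x^j\,.
\]
For small $t$ they stay in disjoint tubes $|w-w_i|<\varepsilon$. We keep the cover unchanged outside the tubes. Over the $i$th tube we replace the two sheets $z^2=w-w_i$ by $z^2=w-w_i-\sum_jt_{ij}x^j$. The result is a cover $\widetilde\cX\to W\times T$ which is smooth over $T$. The preimage of $P$ in the fibre $\tX_t$ is a smooth connected curve $C_t$ of genus $g$ and self-intersection $-k$. Let $\kappa$ be the Kodaira--Spencer map of the family $\tX_t\setminus C_t$, with values in $H^1(\tX\setminus C,\Theta)$.

\begin{lemma}\label{ks}
The rank of $\kappa$ is $h^1(\Theta_{\tX})-2p_g+g+1-k$.
\end{lemma}
\begin{proof}
The sheaf $\Theta_W(-\log P)$ equals $\sigma^*\Theta_B(-P)\simeq\cO(1)^2$. Hence the differential of $\rho$ gives an exact sequence
\[
0\to\Theta_{\tX}(-\log C)\to\cO_{\tX}(-C)^2\to\mathcal N\to0\,.
\]
The sheaf $\mathcal N$ is supported on the $b$ ramification discs, and on each of them it is freely generated by $\partial/\partial w$. In particular $H^1(\mathcal N)=0$. As for any family of maps (\cite{Ho}), the Kodaira--Spencer class of the pairs $(\tX_t,C_t)$ in the direction $t_{ij}$ is, up to sign, the coboundary of $\partial\rho/\partial t_{ij}\in H^0(\mathcal N)$. This section is $x^j\partial/\partial w$ on the $i$th disc and zero on the others. For $N$ large these classes span the image of the coboundary map, since that image has finite length. Its dimension is
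\[
h^1(\Theta_{\tX}(-\log C))-2(p_g-g)\,.
\]
The normal bundle of $C$ has $h^0=0$ and $h^1=g-1+k$, so
\[
h^1(\Theta_{\tX}(-\log C))=h^1(\Theta_{\tX})-(g-1+k)\,.
\]

It remains to see that restriction to $\tX\setminus C$ is injective on $H^1(\Theta_{\tX}(-\log C))$. This sheaf is $p^*F$, where $F$ is the Atiyah bundle of $L$. Laurent expansion along the fibres of $p$ shows that $H^1(\tX,p^*F)$ is a direct summand of $H^1(\tX\setminus C,p^*F)$.
\end{proof}

To blow the family down we need to control the trace zero part $\cE$ of the direct image of $\cO_{\widetilde\cX}$. It is a vector bundle on $W\times T$ which deforms $\cE_0$.

\begin{lemma}\label{split}
Every linear subspace $T'\subseteq T$ contains an analytic germ $T_0$ of dimension at least $\dim T'-u$ such that, near $P\times\{0\}$, the restriction of $\cE$ to $W\times T_0$ is isomorphic to the pull-back of $\cE_0$.
\end{lemma}
\begin{proof}
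Let $\cH=\mathcal Hom(\cE_0,\cE)$ on $W\times T'$. The stalk of $R^1\sigma_*\cH$ at the origin is a finite $\cO_{T'}$-module. Its formation commutes with base change, since the fibres of $\sigma$ have dimension at most one. It is therefore minimally generated by $u$ elements. Let $T_0$ be defined by the entries of a presentation matrix with $u$ rows. For an Artinian quotient $A$ of $\cO_{T'}$ we then have $\Spec A\subseteq T_0$ if and only if $h^1(\cH_A)=u\dim_\CC A$.

Suppose $\Spec A\subseteq T_0$, and let $A'$ be a quotient of $A$ by an ideal of length one. Counting dimensions in the long exact sequence of $0\to\cH_\CC\to\cH_A\to\cH_{A'}\to0$ shows that $H^0(\cH_A)\to H^0(\cH_{A'})$ is surjective. So the identity of $\cE_0$ lifts to all orders over $T_0$. By the theorem on formal functions there is a section of $\cH$ over $T_0$, defined near $P\times\{0\}$, which is the identity on $P\times\{0\}$. It is an isomorphism by Nakayama's lemma.

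To estimate the dimension, cover $W$ by two Stein open sets and trivialize the deformation $\cH$ formally on each. The \v Cech differential becomes a map $D_t:\mathcal C^0[[t]]\to\mathcal C^1[[t]]$. Write $\mathcal C^1=D_0(\mathcal C^0)\oplus H$ with $\dim H=u$. Solving order by order, we find $s\in\mathcal C^0[[t]]$ whose constant term is the identity and for which $D_ts\in H[[t]]$. Let $J$ be the ideal generated by the $u$ components of $D_ts$; they vanish at $t=0$. If $J$ maps to zero in an Artinian quotient $A$, then $s$ is an isomorphism $\cE_0\otimes A\to\cE_A$, so $\Spec A\subseteq T_0$. Hence $J$ contains the ideal of $T_0$, and $\dim T_0\ge\dim T'-u$.
\end{proof}

The difference between our upper bound for the smoothing components and our lower bound for the family is
\begin{equation}\label{delta}
\begin{split}
\delta(f)&:=\beta(X)-(\operatorname{rank}\kappa-u)\\
&\phantom{:}=14p_g-2h^1(\omega_{\tX}^{-1})+2\ell(X)+u-g+k-1\,.
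\end{split}
\end{equation}

\begin{proposition}\label{criterion}
If $\delta(f)\le0$, then $X$ deforms to a non-smoothable normal surface singularity of multiplicity $k$. It is resolved by one smooth curve of genus $g$ and self-intersection $-k$, and it is Gorenstein if $X$ is.
\end{proposition}
\begin{proof}
Let $T'$ be a linear complement to the kernel of $\kappa$, and take $T_0\subseteq T'$ as in Lemma~\ref{split}. For $d\ge0$ the direct image of $\cO(-d)=\cO(dP)$ under $\sigma$ is $\cO$, both over $T_0$ and in each fibre. So the direct image of $\cO_{\widetilde\cX}$ on $B\times T_0$ is a free algebra of rank $k$, and its formation commutes with restriction to the fibres. It defines a deformation of $X$ over $T_0$, whose fibre $X_t$ is the normal surface obtained by contracting $C_t$. The functions $x,y$ generate $\cO(-C_t)$, so the only singular point of $X_t$ has multiplicity $-C_t^2=k$.

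Let $T_0\to\Def(X)$ be a map inducing this deformation. Its tangent map, followed by $T^1_X\to H^1(\tX\setminus C,\Theta)$, is a restriction of $\kappa|_{T'}$ and is therefore injective. So $T_0$ is embedded in $\Def(X)$. As $\delta(f)\le0$, it has an irreducible component $T_1$ of dimension at least $\beta(X)$. All fibres over $T_1$ are singular, so a smoothing component containing $T_1$ would have dimension greater than $\beta(X)$. This is excluded by Proposition~\ref{upper}. A general point $t\in T_1$ thus lies on no smoothing component, and the singular point of $X_t$ is not smoothable. The last statement holds because the Gorenstein property is open in flat families.
\end{proof}

We will obtain $f$ from a simply branched cover $f_1:C_1\to\PP^1$ by pulling back along a map $h:\PP^1\to\PP^1$ of degree $e$ which is unramified over the branch points of $f_1$. The pull-back is smooth and simply branched, and the numbers $d_i$ and $n_i$ are multiplied by $e$. In particular $h^0(\cO_C)=1$, so $C$ is connected. The two forms defining $h$ give a cover $\CC^2\to\CC^2$ of degree $e^2$. The modules $\cO_X$, $\omega_X$ and $\omega_X^{[2]}$ arise by this flat base change from the corresponding modules on the cone $X_1$ of $f_1$. Consequently
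\begin{equation}\label{basechange}
\ell(X)=e^2\ell(X_1)\,.
\end{equation}

\subsection{Multiplicity at least seven}

\begin{lemma}\label{curve}
For $k\ge6$ there is a simply branched cover $f_1$ of degree $k$, and there are integers $a_1,\dots,a_k\ge0$ with sum $3k-9$, such that
\[
d_i=3\,,\qquad n_i=a_i+6\,,\qquad 2\ell(X_1)\le\sum_ia_i(a_i+1)\,.
\]
\end{lemma}
\begin{proof}
Let $C_1$ be a general curve of genus $2k-2$, with canonical class $K$. The Brill--Noether number for rank $k-2$ and degree $3k-6$ is zero. Let $A$ be a line bundle carrying a series of this kind as in Theorem~\ref{jp}. By the Brill--Noether theorem $h^0(A)=k-1$, and $L=K-A$ is a base point free pencil of degree $k$. Let $f_1$ be the cover it defines. It is simply branched, since covers with fewer than $6k-6$ branch points depend on fewer than $6k-9=\dim\mathcal M_{2k-2}$ moduli.

The Gieseker--Petri theorem and the base point free pencil trick give $H^0(K-2L)=0$. Thus $H^1(2L)=0$, which means that all $d_i\le3$. Their sum is $3(k-1)$, so all $d_i=3$.

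Write $f_{1*}(2A)=\bigoplus\cO(a_i)$. Since $2\omega_{f_1}=2A+6L$, we have $n_i=a_i+6$. The space $H^1(2A-L)$ is dual to $H^0(3L-K)$. The bundle $3L-K$ has degree $6-k\le0$, and it is not trivial because $H^0(K-2L)=0$. So this space vanishes and all $a_i\ge0$. Riemann--Roch gives $h^0(2A)=4k-9$, whence $\sum a_i=3k-9$.

Now $\binom k2-(4k-9)=(k-3)(k-6)/2\ge0$, so $\Sym^2H^0(A)\to H^0(2A)$ is surjective by Theorem~\ref{jp}. As graded modules over $\CC[x,y]$ we have
\[
\omega_{X_1}=\bigoplus_{j\in\mathbb Z}H^0(A+jL)\,,\qquad
\omega_{X_1}^{[2]}=\bigoplus_{j\in\mathbb Z}H^0(2A+jL)=\bigoplus_i\CC[x,y](a_i)\,.
\]
The image of $\Sym^2\omega_{X_1}$ contains the part with $j=0$, and hence the submodule $\bigoplus(x,y)^{a_i}$ which this part generates. That submodule has colength $\sum a_i(a_i+1)/2$.
\end{proof}

Let $f$ be a pull-back of this cover of degree $e$. Then $u=0$, and Lemma~\ref{invariants} together with \eqref{basechange} gives
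\begin{align*}
g&=(k-1)(3e-1)\,,\\
14p_g&=63(k-1)e^2-21(k-1)e\,,\\
2h^1(\omega_{\tX}^{-1})&=e^2\sum(a_i+6)^2-27(k-1)e+2k\,,\\
2\ell(X)&\le e^2\sum a_i(a_i+1)\,.
\end{align*}
We do not need to know the individual $a_i$, because
\[
\sum\bigl((a_i+6)^2-a_i(a_i+1)\bigr)=11(3k-9)+36k=69k-99\,.
\]
Substituting in \eqref{delta} we arrive at
\begin{equation}\label{estimate}
\delta(f)\le6(6-k)e^2+3(k-1)e-2\,.
\end{equation}

\begin{theorem}\label{seven}
For every $k\ge7$ there is a non-smoothable normal surface singularity of multiplicity $k$. It can be chosen so that it is resolved by one smooth curve of genus $8(k-1)$ and self-intersection $-k$.
\end{theorem}
\begin{proof}
For $e=3$ the right hand side of \eqref{estimate} is $313-45k$, which is negative for $k\ge7$. Apply Proposition~\ref{criterion}.
\end{proof}

\begin{remark}
The right hand side of \eqref{estimate} is also negative for $e=k\ge7$. Then $g=(k-1)(3k-1)$, and the singularity has the same resolution graph as the hypersurface $z^k=x^{6k}+y^{6k}$. So no obstruction depending only on the link can detect these examples.
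\end{remark}

\subsection{Gorenstein singularities}
Let $f_1$ instead be a simply branched cover of degree $k$ by a curve of genus one. Since $\sum(d_i-1)=1$, its numbers $d_i$ are $1,\dots,1,2$. For a pull-back $f$ of degree $e$ we have $\omega_f=2eL$. Therefore $X$ is Gorenstein, $\ell(X)=0$, and
\begin{align*}
f_*\cO_C&=\cO\oplus\cO(-e)^{k-2}\oplus\cO(-2e)\,,\\
f_*\omega_f^{\otimes2}&=\cO(4e)\oplus\cO(3e)^{k-2}\oplus\cO(2e)\,.
\end{align*}
Lemma~\ref{invariants} now yields
\begin{align*}
g&=ke-k+1\,, & 2p_g&=(k+2)e^2-ke\,,\\
2h^1(\omega_{\tX}^{-1})&=(9k+2)e^2-9ke+2k\,, & 2u&=(k-2)(e^2-e)\,,
\end{align*}
so that
\begin{equation}\label{gorenstein}
2\delta(f)=(22-3k)e^2+(k+2)e-4\,.
\end{equation}

\begin{theorem}\label{eight}
For every $k\ge8$ there is a non-smoothable normal Gorenstein surface singularity of multiplicity $k$.
\end{theorem}
\begin{proof}
For $e=5$ formula \eqref{gorenstein} gives $\delta(f)=278-35k$, which is negative for $k\ge8$. Apply Proposition~\ref{criterion}.
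\end{proof}

\begin{remark}
For $e=1$ the singularities are simple elliptic and $\delta(f)=10-k$. In this case the criterion gives exactly Pinkham's bound $k\ge10$.
\end{remark}

\section{About multiplicity six}\label{six}

We do not know whether every normal surface singularity of multiplicity six is smoothable, and neither of our arguments reaches this case. The proof of Theorem~\ref{five} depends on the fact that a Gorenstein cover of degree at most five is given by a section of a vector bundle which is subject to no equations. We have no such description in degree six. The construction leading to Theorem~\ref{seven} does apply for $k=6$, but the quadratic term in \eqref{estimate} vanishes there. What remains is $\delta(f)\le15e-2$, which decides nothing.

\begin{thebibliography}{ACGH}

\bibitem[ACGH]{ACGH} E.~Arbarello, M.~Cornalba, P.~Griffiths and J.~Harris, \emph{Geometry of algebraic curves I}, Springer, 1985.

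\bibitem[Ar]{Ar} M.~Artin, \emph{Algebraic construction of Brieskorn's resolutions}, J. Algebra \textbf{29} (1974).

\bibitem[Bh1]{Bh1} M.~Bhargava, \emph{Higher composition laws III: The parametrization of quartic rings}, Ann. of Math. \textbf{159} (2004).

\bibitem[Bh2]{Bh2} M.~Bhargava, \emph{Higher composition laws IV: The parametrization of quintic rings}, Ann. of Math. \textbf{167} (2008).

\bibitem[Bi]{Bi} J.~Bingener, \emph{Offenheit der Versalit\"at in der analytischen Geometrie}, Math. Z. \textbf{173} (1980).

\bibitem[BE]{BE} D.~Buchsbaum and D.~Eisenbud, \emph{Algebra structures for finite free resolutions, and some structure theorems for ideals of codimension 3}, Amer. J. Math. \textbf{99} (1977).

\bibitem[Ca]{Ca} G.~Casnati, \emph{Covers of algebraic varieties II. Covers of degree 5 and construction of surfaces}, J. Algebraic Geom. \textbf{5} (1996).

\bibitem[CE]{CE} G.~Casnati and T.~Ekedahl, \emph{Covers of algebraic varieties I. A general structure theorem, covers of degree 3, 4 and Enriques surfaces}, J. Algebraic Geom. \textbf{5} (1996).

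\bibitem[Gr1]{Gr1} G.-M.~Greuel, \emph{On deformation of curves and a formula of Deligne}, Algebraic geometry (La R\'abida, 1981), Lecture Notes in Math. 961, Springer, 1982.

\bibitem[Gr2]{Gr2} G.-M.~Greuel, \emph{Deformation and smoothing of singularities}, arXiv:1903.03661.

\bibitem[GL]{GL} G.-M.~Greuel and E.~Looijenga, \emph{The dimension of smoothing components}, Duke Math. J. \textbf{52} (1985).

\bibitem[Ho]{Ho} E.~Horikawa, \emph{On deformations of holomorphic maps I}, J. Math. Soc. Japan \textbf{25} (1973).

\bibitem[Ia]{Ia} A.~Iarrobino, \emph{Reducibility of the families of 0-dimensional schemes on a variety}, Invent. Math. \textbf{15} (1972).

\bibitem[JP]{JP} D.~Jensen and S.~Payne, \emph{Tropical independence II: The maximal rank conjecture for quadrics}, Algebra Number Theory \textbf{10} (2016).

\bibitem[LVW]{LVW} A.~Landesman, R.~Vakil and M.~M.~Wood, \emph{Low-degree Hurwitz stacks in the Grothendieck ring}, Compos. Math. \textbf{160} (2024).

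\bibitem[Lo]{Lo} E.~Looijenga, \emph{Riemann--Roch and smoothings of singularities}, Topology \textbf{25} (1986).

\bibitem[LW]{LW} E.~Looijenga and J.~Wahl, \emph{Quadratic functions and smoothing surface singularities}, Topology \textbf{25} (1986).

\bibitem[Mu]{Mu} D.~Mumford, \emph{A remark on the paper of M. Schlessinger}, Rice Univ. Studies \textbf{59} (1973).

\bibitem[PS]{PS} H.~Park and D.~Shin, \emph{Positivity of Wahl defects and specialization of reflexive powers of the canonical sheaf}, arXiv:2610.21092.

\bibitem[Pi]{Pi} H.~Pinkham, \emph{Deformations of algebraic varieties with $G_m$ action}, Ast\'erisque \textbf{20} (1974).

\bibitem[Sch]{Sch} M.~Schaps, \emph{Deformations of Cohen--Macaulay schemes of codimension 2 and non-singular deformations of space curves}, Amer. J. Math. \textbf{99} (1977).

\bibitem[Wa1]{Wa1} J.~Wahl, \emph{Smoothings of normal surface singularities}, Topology \textbf{20} (1981).

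\bibitem[Wa2]{Wa2} J.~Wahl, \emph{Milnor and Tjurina numbers for smoothings of surface singularities}, arXiv:1307.6491.

\bibitem[Wal]{Wal} R.~Waldi, \emph{Deformation von Gorenstein-Singularit\"aten der Kodimension 3}, Math. Ann. \textbf{242} (1979).

\bibitem[Wo]{Wo} M.~M.~Wood, \emph{Parametrizing quartic algebras over an arbitrary base}, Algebra Number Theory \textbf{5} (2011).

\end{thebibliography}
\end{document}
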